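# Algebraic K-theory of group rings modulo cyclic subgroups: a trace methods approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an arbitrary discrete group, the cofiber of the K-theoretic assembly map is unchanged by nilpotent extensions of the coefficients, provided the family contains the cyclic subgroups. Hence, for every group, the Farrell–Jones conjecture for Waldhausen's A-theory is equivalent to the corresponding conjecture for integral group rings, and the two obstruction spectra agree. The obstruction also satisfies excision and cdh-descent in the coefficient ring, in all characteristics. We do not prove the conjecture itself.

## 1. Introduction

Let $G$ be a discrete group and $\mathcal F$ a family of subgroups. Write $\mathrm{Or}_{\mathcal F}G$ for the category of orbits $G/H$ with $H\in\mathcal F$, and $E_{\mathcal F}G$ for the classifying space. Following Davis–Lück [DL], a functor $\mathbf E$ from $G$-sets to spectra has an *assembly map*
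$$\operatorname*{hocolim}_{G/H\in \mathrm{Or}_{\mathcal F}G}\mathbf E(G/H)\longrightarrow \mathbf E(\mathrm{pt}).$$
We denote by $\mathrm{cyc}\subset\mathrm{fbc}\subset\mathrm{vcyc}$ the families of cyclic, finite-by-cyclic and virtually cyclic subgroups.

A *coefficient system* for $G$ is a small spectral category $\mathcal A$ with connective morphism spectra and a strict $G$-action. Rings, connective ring spectra and additive categories with $G$-action are examples. For a $G$-set $S$, let $\mathcal A*_GS$ be the spectral category with objects $(s,x)\in S\times\operatorname{obj}\mathcal A$ and morphism spectra
$$(\mathcal A*_GS)\big((s,x),(s',x')\big)=\bigvee_{g\in G,\ gs=s'}\mathcal A(gx,x').$$
Composition is given by $(g',f')\circ(g,f)=(g'g,\,f'\circ g'f)$. For a ring spectrum $R$ with trivial action, $R*_GG/H$ is equivalent to the group ring $R[H]$. For additive categories this is the construction of Bartels–Reich [BR].

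Let $\mathbf K$ denote the nonconnective K-theory of perfect modules, and put
$$\mathbf W_{\mathcal F}(\mathcal A)=\operatorname{cofiber}\Big(\operatorname*{hocolim}_{\mathrm{Or}_{\mathcal F}G}\mathbf K(\mathcal A*_GG/H)\to\mathbf K(\mathcal A*_G\mathrm{pt})\Big).$$
The Farrell–Jones conjecture [FJ] with coefficients in $\mathcal A$ asserts that $\mathbf W_{\mathrm{vcyc}}(\mathcal A)$ is contractible. Davis–Quinn–Reich [DQR] showed that for additive categories one may replace $\mathrm{vcyc}$ by $\mathrm{fbc}$. Their theorem removes subgroups from the conjecture, for all groups at once. We ask how much of the coefficients can be removed in the same generality.

A functor $\varphi\colon\mathcal A\to\mathcal B$ of connective spectral categories is a *nilpotent extension* if it is bijective on objects, $\pi_0\mathcal A\to\pi_0\mathcal B$ is full, and the kernel $I$ of this functor satisfies $I^N=0$ for some $N$. For coefficient systems we require $\varphi$ to be equivariant. The basic examples are $\mathbb S\to\mathbb Z$ and $R\to R/I$ for a nilpotent ideal $I$.

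Our main result, proved in Section 2, makes no assumption on the group.

**Theorem 1.1.** *Let $G$ be any group and $\mathcal F$ a family of subgroups. The following are equivalent.*

1. *$\mathcal F$ contains every cyclic subgroup of $G$.*
2. *Every nilpotent extension $\mathcal A\to\mathcal B$ of coefficient systems induces an equivalence $\mathbf W_{\mathcal F}(\mathcal A)\to\mathbf W_{\mathcal F}(\mathcal B)$.*

In other words, the Farrell–Jones conjecture for the relative K-theory of a nilpotent extension holds integrally for all groups, and cyclic subgroups suffice for it.

For a space $X$, let $\mathbf A(X)$ be its nonconnective A-theory and $\Pi X$ its fundamental groupoid. Let $\mathbf{Wh}^{\mathrm{Top}}(X)$ and $\mathbf{Wh}^{\mathrm{Diff}}(X)$ be its Whitehead spectra, which govern stable pseudoisotopies. The definitions are recalled in Section 3.

**Corollary 1.2.** *Let $G$ be any group, $Y$ a free $G$-CW-complex, and $\mathcal F\supset\mathrm{cyc}$. The assembly maps for the four functors sending $G/H$ to*
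$$\mathbf A(Y/H),\qquad \mathbf{Wh}^{\mathrm{Top}}(Y/H),\qquad \mathbf{Wh}^{\mathrm{Diff}}(Y/H),\qquad \mathbf K\big(\mathbb Z\,\Pi(Y/H)\big)$$
*have equivalent cofibers.*

*In particular, the A-theoretic Farrell–Jones conjecture holds for a connected CW-complex $X$ if and only if the K-theoretic conjecture holds for $\mathbb Z[\pi_1X]$. The fibered versions of the two conjectures are also equivalent.*

**Example 1.3.** Let $G$ be torsion-free, and let $\mathbf{Wh}^{\mathbb Z}(G)$ be the cofiber of $BG_+\wedge\mathbf K(\mathbb Z)\to\mathbf K(\mathbb ZG)$. There is a cofiber sequence
$$\operatorname*{hocolim}_{G/C\in\mathrm{Or}_{\mathrm{cyc}}G}\mathbf{Wh}^{\mathrm{Top}}(BC)\longrightarrow\mathbf{Wh}^{\mathrm{Top}}(BG)\longrightarrow\mathbf{Wh}^{\mathbb Z}(G).$$
If every nontrivial element has cyclic centralizer, the first term is a wedge of copies of $\mathbf{Wh}^{\mathrm{Top}}(S^1)$, one for each conjugacy class of maximal infinite cyclic subgroups. For a closed negatively curved manifold this is Farrell and Jones's sum over closed geodesics. Here it appears with no geometric hypothesis.

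For our second main result let $R$ be a ring, or a connective ring spectrum, with trivial action. We say that $(G,\mathcal F)$ *satisfies the conjecture for $R$* if $\mathbf W_{\mathcal F}(R)\simeq *$. Regular rings are understood to be noetherian, but need not be commutative.

**Theorem 1.4.** *Let $G$ be any group and $\mathcal F\supset\mathrm{cyc}$.*

1. *Let $A\to B$ be a ring homomorphism mapping a two-sided ideal $I$ isomorphically onto a two-sided ideal $J$. Then there is a cofiber sequence*
$$\mathbf W_{\mathcal F}(A)\to\mathbf W_{\mathcal F}(B)\vee\mathbf W_{\mathcal F}(A/I)\to\mathbf W_{\mathcal F}(B/J).$$
2. *If $(G,\mathcal F)$ satisfies the conjecture for all henselian valuation rings, then it does so for every connective ring spectrum with commutative $\pi_0$.*
3. *If $(G,\mathcal F)$ satisfies the conjecture for all regular rings, then it does so for every connective ring spectrum whose $\pi_0$ is one of the following:*
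   - *an artinian ring;*
   - *a ring that is finitely generated as an abelian group;*
   - *a commutative $\mathbb Q$-algebra;*
   - *a quasi-excellent commutative ring of dimension at most three.*

The hypothesis of (3) is sometimes available from algebra alone.

**Corollary 1.5.** *Let $G$ lie in Waldhausen's class $\mathrm{Cl}$ of [Wa, Section 19]. Then $(G,\mathrm{cyc})$ satisfies the conjecture for all ring spectra in Theorem 1.4(3). The A-theoretic conjecture holds for every connected CW-complex with fundamental group $G$.*

**Remark 1.6.** Theorem 1.1 and the result of [DQR] with coefficients give $\mathbf W_{\mathrm{fbc}}(\mathcal A)\simeq\mathbf W_{\mathrm{vcyc}}(\mathcal A)$ for every coefficient system. For A-theory this reduction is due to Ullmann–Winges [UW].

The A-theoretic conjecture has been proved for many groups by rebuilding the controlled arguments of the linear case in a nonlinear setting [UW, ELPUW, BKW]. By Corollary 1.2, its validity for a group already follows from the linear statement.

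Our proof is short because it rests on deep results of others.

- Lück–Reich [LR] and Lück–Reich–Rognes–Varisco [LRRV1] showed that Hochschild homology and $\mathrm{THH}$ of group rings are assembled from cyclic subgroups. Lemma 2.1 is their argument with twisted coefficients.
- Assembly for $\mathrm{TC}$ was studied in [LRRV2]. The colimit theorem we use, and its application to the $p$-adic assembly map for $\mathrm{TC}$, are due to Clausen–Mathew–Morrow [CMM].
- Nilpotent extensions with many objects were studied by Elmanto–Sosnilo [ES].
- The closest precedent for Theorem 1.4 is the work of Cortiñas–Rodríguez Cirone [CR]. They used cyclic homology and descent to pass from smooth to arbitrary commutative $\mathbb Q$-algebras, so that case of (3) is theirs.

We do not know of an earlier statement of Theorem 1.1, Corollary 1.2, or the other cases of Theorem 1.4.

These results fall short of the central problem. They give no new information about $\mathbf W_{\mathrm{vcyc}}(\mathbb Z)$ itself, and they do not cover nonconnective coefficients.

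## 2. Proof of Theorem 1.1

We may assume that all morphism spectra are cofibrant. Indeed, a functorial cofibrant replacement that is the identity on objects inherits the $G$-action. For a spectral category $\mathcal D$ set
$$\mathrm{HC}(\mathcal D)=(\mathrm{THH}(\mathcal D)_{\mathbb Q})_{hS^1},\qquad \mathrm{HN}(\mathcal D)=(\mathrm{THH}(\mathcal D)_{\mathbb Q})^{hS^1}.$$
For a functor $F$ and a map $\varphi$, let $F(\varphi)$ denote the homotopy fiber of the induced map.

We use three published results. In (A) and (B), $\varphi$ is a nilpotent extension of connective ring spectra.

**(A)** For every prime $p$, the cyclotomic trace $\mathbf K(\varphi)/p\to\mathrm{TC}(\varphi)/p$ is an equivalence [DGM, Theorem 7.0.0.2].

**(B)** The Chern character $\mathbf K(\varphi)_{\mathbb Q}\to\mathrm{HN}(\varphi)$ and the norm map $\Sigma\,\mathrm{HC}(\varphi)\to\mathrm{HN}(\varphi)$ are equivalences. This is Goodwillie's theorem [Go]; see [LT, Section 3] for ring spectra.

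**(C)** The functor $\mathrm{TC}/p$ from connective cyclotomic spectra to spectra preserves all colimits [CMM, Section 2].

In (A) and (B) it does not matter whether connective or nonconnective K-theory is used, since $\varphi$ induces an isomorphism on $K_n$ for $n\le 0$. We also use that the forgetful functor from cyclotomic spectra to spectra preserves colimits and detects equivalences [NS, Section II.1].

**Lemma 2.1.** *If $\mathcal F\supset\mathrm{cyc}$, the assembly map for $S\mapsto F(\mathcal A*_GS)$ is an equivalence for $F=\mathrm{THH}$, $F=\mathrm{HC}$ and $F=\mathrm{TC}/p$.*

*Proof.* The spectrum $\mathrm{THH}(\mathcal A*_GS)$ is the realization of the cyclic bar construction $B_\bullet(S)$. A wedge summand of $B_q(S)$ is indexed by objects $(s_i,x_i)$ and elements $g_i\in G$ with $g_is_i=s_{i+1}$, where $i\in\mathbb Z/(q+1)$. The $s_i$ are determined by $s_0$, and the only condition on $s_0$ is that it be fixed by $g_q\cdots g_0$. Hence, naturally in $S$,
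$$B_q(S)\cong\bigvee_{x_0,\dots,x_q}\ \bigvee_{g_0,\dots,g_q}\ (S^{g_q\cdots g_0})_+\wedge\bigwedge_{i}\mathcal A(g_ix_i,x_{i+1}).$$

The bar construction for $\operatorname{hocolim}_{\mathrm{Or}_{\mathcal F}G}G/H$ is a model for $E_{\mathcal F}G$, and it commutes with taking fixed points. For every $g\in G$ we therefore have
$$\operatorname*{hocolim}_{\mathrm{Or}_{\mathcal F}G}(G/H)^g\simeq(E_{\mathcal F}G)^{\langle g\rangle}\simeq\mathrm{pt},$$
because $\langle g\rangle\in\mathcal F$. So the assembly map for each $B_q$ is an equivalence. Realization commutes with homotopy colimits, which proves the claim for $\mathrm{THH}$.

The diagram $G/H\mapsto\mathrm{THH}(\mathcal A*_GG/H)$ takes values in connective cyclotomic spectra. By what we have just shown, its colimit in that category is $\mathrm{THH}(\mathcal A*_G\mathrm{pt})$. The claim for $\mathrm{TC}/p$ follows from (C). The claim for $\mathrm{HC}$ follows because rationalization and homotopy orbits preserve colimits. ∎

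**Lemma 2.2.** *For a nilpotent extension $\psi\colon\mathcal D\to\mathcal D'$ of connective spectral categories there are equivalences, natural in $\psi$,*
$$\mathbf K(\psi)/p\simeq\mathrm{TC}(\psi)/p,\qquad \mathbf K(\psi)_{\mathbb Q}\simeq\Sigma\,\mathrm{HC}(\psi).$$

*Proof.* For a finite set $T$ of objects let $\mathcal D_T$ be the full subcategory on $T$. It is Morita equivalent to the connective ring spectrum $\operatorname{End}(\bigoplus_{x\in T}x)$. Under this equivalence the restriction $\psi_T$ of $\psi$ becomes a nilpotent extension of ring spectra. So (A) and (B) apply to $\psi_T$.

The category $\mathcal D$ is the filtered colimit of the $\mathcal D_T$. The functors $\mathbf K$, $\mathrm{THH}$ and $\mathrm{HC}$ preserve this colimit, and so does $\mathrm{TC}/p$ by (C). The cyclotomic trace is natural for spectral categories, so the first equivalence is the colimit of the equivalences (A).

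For the second, put $\mathrm{HN}^f(\mathcal D)=\operatorname{hocolim}_T\mathrm{HN}(\mathcal D_T)$. This is a functor of $\mathcal D$, since a functor sends a finite set of objects to a finite set. Passing to the colimit over $T$ gives natural maps
$$\mathbf K(\mathcal D)_{\mathbb Q}\longrightarrow\mathrm{HN}^f(\mathcal D)\longleftarrow\Sigma\,\mathrm{HC}(\mathcal D).$$
As $\psi$ is bijective on objects, the colimits for $\mathcal D$ and $\mathcal D'$ have the same index set. By (B), both maps are equivalences on the fibers of $\psi$. ∎

*Proof of Theorem 1.1.* Let $\varphi\colon\mathcal A\to\mathcal B$ be a nilpotent extension of coefficient systems, with kernel $I$ on $\pi_0$. For a $G$-set $S$, the functor $\varphi_S=\varphi*_GS$ is bijective on objects and full on $\pi_0$, with kernel $\bigoplus_{gs=s'} I(gx,x')$. Since $I$ is $G$-invariant and $I^N=0$, a composite of $N$ morphisms in this kernel vanishes. So $\varphi_S$ is a nilpotent extension.

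Let $X$ be the cofiber of the assembly map for $S\mapsto\mathbf K(\varphi_S)$. Homotopy colimits of spectra commute with homotopy fibers, so $X$ is the fiber of $\mathbf W_{\mathcal F}(\mathcal A)\to\mathbf W_{\mathcal F}(\mathcal B)$.

Assume (1). By Lemma 2.2, $X/p$ is the cofiber of the assembly map for $S\mapsto\mathrm{TC}(\varphi_S)/p$. It is contractible by Lemma 2.1, applied to $\mathcal A$ and to $\mathcal B$. This holds for every prime, so $X\simeq X_{\mathbb Q}$.

By Lemma 2.2 again, $X_{\mathbb Q}$ is the cofiber of the assembly map for $S\mapsto\Sigma\,\mathrm{HC}(\varphi_S)$. This too is contractible by Lemma 2.1. Hence $X\simeq *$, which is (2).

Conversely, suppose $\langle g\rangle\notin\mathcal F$. Let $\varphi$ be $\mathbb Q[\varepsilon]/(\varepsilon^2)\to\mathbb Q$ with trivial action. By Lemma 2.2, the spectrum $\mathbf K(\varphi_{G/H})_{\mathbb Q}$ has no homotopy below degree one. Its $\pi_1$ is the relative $\mathrm{HC}_0$, namely the $\mathbb Q$-vector space on the conjugacy classes of $H$.

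The image of the rationalized assembly map on $\pi_1$ is therefore spanned by the conjugacy classes of $G$ that meet a member of $\mathcal F$. The class of $g$ is not among them. So $X\not\simeq *$ and (2) fails. ∎

## 3. Whitehead spectra as K-theory with coefficients

This section translates Theorem 1.1 into the language of spaces.

Let $\mathcal PX$ be the Moore path category of a CW-complex $X$, with discrete set of objects. Put $\mathbf A(X)=\mathbf K(\Sigma^\infty_+\mathcal PX)$. For connected $X$ this is $\mathbf K(\mathbb S[\Omega X])$. The Whitehead spectra are defined by the natural cofiber sequences
$$X_+\wedge\mathbf A(\mathrm{pt})\to\mathbf A(X)\to\mathbf{Wh}^{\mathrm{Top}}(X),\qquad X_+\wedge\mathbb S\to\mathbf A(X)\to\mathbf{Wh}^{\mathrm{Diff}}(X).$$
For a compact manifold and $k\geq0$, the group $\pi_{k+2}$ of the appropriate Whitehead spectrum is $\pi_k$ of the stable pseudoisotopy space [WJR].

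For a free $G$-CW-complex $Y$ let $\mathcal A_Y=\Sigma^\infty_+\mathcal PY$ and $\mathcal B_Y=\mathbb Z\,\Pi Y$. Both are coefficient systems. The linearization $\mathcal A_Y\to\mathcal B_Y$ is an isomorphism on $\pi_0$, so it is a nilpotent extension.

**Lemma 3.1.** *Write $Y_S=(S\times Y)/G$, so that $Y_{G/H}=Y/H$.*

1. *There are equivalences, natural in $S$,*
$$\mathbf K(\mathcal A_Y*_GS)\simeq\mathbf A(Y_S),\qquad\mathbf K(\mathcal B_Y*_GS)\simeq\mathbf K(\mathbb Z\,\Pi Y_S).$$
2. *For every spectrum $Z$ and every family, the assembly map for $S\mapsto (Y_S)_+\wedge Z$ is an equivalence.*

*Proof.* (1) Define a functor $\mathcal A_Y*_GS\to\Sigma^\infty_+\mathcal PY_S$ on objects by $(s,y)\mapsto[s,y]$. If $gs=s'$ and $\gamma$ is a path from $gy$ to $y'$, send $(g,\gamma)$ to the path $[s',\gamma]$. This path runs from $[s',gy]=[s,y]$ to $[s',y']$.

The functor respects composition, is natural in $S$, and is surjective on objects. Since $S\times Y\to Y_S$ is a principal $G$-covering, unique path lifting shows that it is an equivalence on morphism spectra. So it induces an equivalence on K-theory. The same holds after applying $\pi_0$ to the morphism spectra, which gives the second equivalence.

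(2) The homotopy colimit of the spaces $Y_{G/H}$ is $(E_{\mathcal F}G\times Y)/G$. As $Y$ is free, the projection to $Y/G$ is a fiber bundle with contractible fiber $E_{\mathcal F}G$. ∎

*Proof of Corollary 1.2.* By Lemma 3.1(1), the cofibers for the first and fourth functors are $\mathbf W_{\mathcal F}(\mathcal A_Y)$ and $\mathbf W_{\mathcal F}(\mathcal B_Y)$. They are equivalent by Theorem 1.1. By Lemma 3.1(2) and the defining cofiber sequences, the cofibers for the two Whitehead spectra agree with the one for $\mathbf A$.

The conjecture for $X$ is the case where $Y$ is the universal cover of $X$. The fibered versions allow $Y$ to be any $G$-cover. ∎

*Proof of the claims in Example 1.3.* Take $Y=EG$. If $C$ is trivial or infinite cyclic, then $BC_+\wedge\mathbf K(\mathbb Z)\to\mathbf K(\mathbb ZC)$ is an equivalence, by the fundamental theorem for regular rings. Lemma 3.1(2) therefore identifies $\mathbf W_{\mathrm{cyc}}(\mathcal B_{EG})$ with $\mathbf{Wh}^{\mathbb Z}(G)$. The cofiber sequence now follows from Corollary 1.2.

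Suppose that centralizers of nontrivial elements are cyclic. Then each nontrivial element lies in a unique maximal cyclic subgroup $C$, namely its centralizer.

Such a $C$ is its own normalizer. If $n$ inverted $C$, then $n^2$ would lie in $C$ and be both fixed and inverted by $n$. Hence $n^4=1$, which is impossible in a torsion-free group.

Let $C$ run through representatives of the conjugacy classes of these subgroups. Checking fixed sets shows that the double mapping cylinder of
$$\coprod_C G/C\longleftarrow\coprod_C G/C\times EG\longrightarrow EG$$
is a model for $E_{\mathrm{cyc}}G$. Since $\mathbf{Wh}^{\mathrm{Top}}(EG)\simeq *$, the associated homology theory vanishes on free $G$-complexes. Its value on $E_{\mathrm{cyc}}G$ is thus $\bigvee_C\mathbf{Wh}^{\mathrm{Top}}(BC)$. ∎

## 4. Proof of Theorem 1.4

Fix $G$ and $\mathcal F\supset\mathrm{cyc}$. A localizing invariant $E$ of small stable $\infty$-categories is *truncating* if $E(R)\to E(\pi_0R)$ is an equivalence for every connective ring spectrum $R$.

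**Lemma 4.1.** *The functor $R\mapsto\mathbf W_{\mathcal F}(R)$ extends to a truncating localizing invariant $\mathbf W$ that preserves filtered colimits.*

*Proof.* Let $\mathbf W(\mathcal D)$ be the cofiber of the assembly map for
$$S\mapsto\mathbf K\big(\mathcal D\otimes\operatorname{Perf}(\mathbb S*_GS)\big).$$
Tensoring with a fixed small stable $\infty$-category preserves exact sequences and filtered colimits. So for each $S$ this is a localizing invariant of $\mathcal D$ that preserves filtered colimits. Both properties pass to homotopy colimits and cofibers.

We have $\operatorname{Perf}(R)\otimes\operatorname{Perf}(\mathbb S*_GS)\simeq\operatorname{Perf}(R*_GS)$, so $\mathbf W(\operatorname{Perf}R)\simeq\mathbf W_{\mathcal F}(R)$. The invariant is truncating by Theorem 1.1. ∎

For a scheme $X$ write $\mathbf W(X)=\mathbf W(\operatorname{Perf}X)$. We use three further results.

**(D)** A truncating invariant is unchanged on dividing a ring by a nilpotent ideal, sends Milnor squares of rings to homotopy cartesian squares, and satisfies cdh-descent [LT, Section 3 and Appendix A].

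**(E)** A cdh-sheaf of spectra on quasi-compact quasi-separated schemes that sends cofiltered limits with affine transition maps to colimits is zero if it vanishes on all henselian valuation rings [EHIK, Section 2.4].

**(F)** Let $X$ be a reduced separated noetherian scheme that is of finite type over $\mathbb Q$, or quasi-excellent of dimension at most three. Then there is a proper birational map $X'\to X$ with $X'$ regular [Hi, CP].

*Proof of Theorem 1.4.* Part (1) follows from Lemma 4.1 and (D).

Since $\mathbf W$ is truncating, it suffices to prove (2) and (3) for discrete rings.

The functor $\operatorname{Perf}$ sends the limits in (E) to filtered colimits. So by Lemma 4.1 and (D), the functor $X\mapsto\mathbf W(X)$ satisfies the assumptions of (E). This proves (2).

For (3), assume that $\mathbf W$ vanishes on regular rings.

*Artinian rings.* The radical is nilpotent and the quotient by it is semisimple, hence regular. So $\mathbf W$ vanishes. In particular it vanishes on finite rings.

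*Rings $A$ that are finitely generated as abelian groups.* Let $T$ be the torsion ideal and choose $m>0$ with $mT=0$. Then $mA\cap T=0$, so $A\to A/T$ maps $mA$ isomorphically onto $m(A/T)$. Both quotient rings are finite, and (1) gives $\mathbf W(A)\simeq\mathbf W(A/T)$. We may therefore assume that $A$ is torsion-free.

The ideal $A\cap\operatorname{rad}(A\otimes\mathbb Q)$ is nilpotent. Dividing by it, we may assume that $A$ is an order in a semisimple $\mathbb Q$-algebra.

Choose a maximal order $M\supset A$ and $k>0$ with $kM\subset A$. Applying (1) to the common ideal $kM$ gives $\mathbf W(A)\simeq\mathbf W(M)$. Maximal orders are hereditary and noetherian, so $\mathbf W(M)\simeq *$.

*Commutative rings.* We show that $\mathbf W(X)\simeq *$ for every separated noetherian scheme $X$ of either kind in (F), by induction on the dimension. By Zariski descent, $\mathbf W$ vanishes on regular schemes and $\mathbf W(X)\simeq\mathbf W(X_{\mathrm{red}})$.

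So let $X$ be reduced, and choose $X'\to X$ as in (F). It is an isomorphism outside a nowhere dense closed subscheme $Z$, whose preimage $Z'$ is nowhere dense in $X'$. Both $Z$ and $Z'$ are of the same kind as $X$ and have smaller dimension. By cdh-descent there is a cofiber sequence
$$\mathbf W(X)\to\mathbf W(X')\vee\mathbf W(Z)\to\mathbf W(Z'),$$
and hence $\mathbf W(X)\simeq *$.

Finally, every commutative $\mathbb Q$-algebra is a filtered colimit of finitely generated ones. ∎

*Proof of Corollary 1.5.* Groups in $\mathrm{Cl}$ are torsion-free. For such a group and a regular ring $R$, Waldhausen proved that $BG_+\wedge\mathbf K(R)\to\mathbf K(RG)$ is an isomorphism on $\pi_n$ for $n\geq0$ [Wa, Section 19].

For $n>0$, the group $K_{-n}(RG)$ is a summand of the cokernel of $K_0(R[\mathbb Z^n])\to K_0(R[\mathbb Z^n]G)$. This cokernel vanishes because $R[\mathbb Z^n]$ is regular. So Waldhausen's map is an equivalence of nonconnective spectra.

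As in the proof of Example 1.3, its cofiber is $\mathbf W_{\mathrm{cyc}}(R)$. Hence Theorem 1.4(3) applies. The statement on A-theory follows from the case $R=\mathbb Z$ and Corollary 1.2, since $\mathrm{cyc}=\mathrm{vcyc}$ in a torsion-free group. ∎
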